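\documentclass{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newenvironment{claim}[1]
    {\par\addvspace{\medskipamount}\noindent\emph{#1.}\em\ \ignorespaces}
    {\normalfont\par\addvspace{\medskipamount}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\aff}[1]{\widetilde{\mathbf{#1}}}

\title{Artin groups of affine type are semihyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Artin group of affine type is semihyperbolic.
In particular, these groups satisfy a quadratic isoperimetric inequality,
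their finitely generated abelian subgroups are undistorted,
and the centralizers of their elements are finitely presented.
The proof uses a quasi-Garside structure whose simple elements are finite
in number up to a shift.
We measure the shift by means of winding numbers and translation numbers
of annular braids, and convert Garside normal forms into quasi-geodesics
over a finite generating set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Artin groups of affine type}

Let $W$ be an irreducible affine reflection group of a Euclidean space of
dimension $n$, and let $A$ be its Artin group. The possible types are:
\begin{enumerate}
\item four infinite families $\aff A_n$, $\aff B_n$, $\aff C_n$ and $\aff D_n$;
\item five exceptions $\aff E_6$, $\aff E_7$, $\aff E_8$, $\aff F_4$ and $\aff G_2$.
\end{enumerate}
Extending work of Digne~\cite{Dig06,Dig12}, McCammond and Sulway~\cite{MS17}
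embedded $A$ in a quasi-Garside group, and thereby solved its word problem.
Paolini and Salvetti~\cite{PS21} proved the $K(\pi,1)$ conjecture for $A$.
The Garside structure in these papers has infinitely many generators,
so it does not by itself describe the word metric of $A$.

It is a long-standing problem to decide which Artin groups are
nonpositively curved, and in particular which of them satisfy a quadratic
isoperimetric inequality.
Those of spherical type and of FC type are biautomatic~\cite{Cha92,HO21}.
Two-dimensional ones satisfy a quadratic inequality~\cite{HO19}, and those
without a label $3$ satisfy one of degree six~\cite{Juh26}.
On the other hand, an Artin group which is not CAT(0) has recently been
announced~\cite{OAI26}.

For affine types the situation is as follows.
The groups of types $\aff A_n$ and $\aff C_n$ are biautomatic, because they
have finite index in central quotients of Artin groups of spherical
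type~\cite{Mos97,CP03,CC05}; see also~\cite{HH23}.
A quadratic inequality for type $\aff B_n$ can be deduced from the relation
with a simplicial arrangement found in~\cite{CMS10}, and type $\aff G_2$ is
two-dimensional.
To our knowledge, the problem has remained open for the types
$\aff D_n$, $\aff E_6$, $\aff E_7$, $\aff E_8$ and $\aff F_4$.

\subsection{Outline and main results}

In this paper, we solve the problem for all affine types by a uniform argument.

\begin{theorem}\label{thm:main}
Every Artin group of affine type is semihyperbolic.
In particular, it satisfies a quadratic isoperimetric inequality.
\end{theorem}

Our starting point is the treatment of type $\aff A$ by
Corran, Lee and Lee~\cite{CLL15}.
There the infinitely many generators of a quasi-Garside monoid are permuted
by a shift, the Garside element acts as a power of this shift,
and the shift is accounted for by a winding number in a braid group of
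type $\mathbf B$.
In \S\ref{sec:prelim} we recall this picture, together with the
quasi-Garside group $G\supset A$ of~\cite{MS17}, to which we carry it over.

In \S\ref{sec:height}, we give a height to each simple element of $G$ that
has an infinite orbit under the shift. The remaining simple elements generate
a product $F$ of braid groups of type $\mathbf B$.
The main point is that heights change under $F$ according to a single
quasimorphism (Proposition~\ref{prop:drift}).
This yields a twisting coordinate on $G$ for each coset of $F$.

In \S\ref{sec:comb}, we insert these twists into the normal forms and show
that $G$ is semihyperbolic.
In \S\ref{sec:Artin}, we use winding numbers to move the resulting paths into
$A$. We then prove Theorem~\ref{thm:main} and give some applications.

The twisting coordinates are modelled on the annular projections of
Masur and Minsky~\cite{MM00}, and the way we add them up is inspired
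by~\cite{BBF15}. Quasimorphisms play a similar role for Artin groups of
extra-large type in~\cite{HMS24}. The view of normal forms as paths of cosets
of the Garside element comes from~\cite{Bes99}.

\smallskip
\emph{Notations.} \
A \emph{constant} depends only on $W$ and on choices made once and for all,
and \emph{bounded} means bounded by a constant.
We write $t\approx t'$ if $|t-t'|$ is bounded.

\section{Preliminary material}\label{sec:prelim}

\subsection{The free group $F_2$ and the braid groups of type $\aff A$}
\label{ssec:model}

The Artin group of type $\aff A_1$ is the free group $F_2$.
It has a quasi-Garside structure with atoms $t_i$, $i\in\Z$, and Garside
element $\Delta=t_it_{i-1}$.
Since $t_{i+2}=\Delta t_i\Delta^{-1}$, a normal form $t_{i_1}t_{i_2}\cdots$
can be rewritten over $\{t_0,t_1,\Delta\}$. Between the $j$-th letter and the
next, one inserts a power of $\Delta$ with exponent close to $(i_{j+1}-i_j)/2$.
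This is the construction that we shall generalize.

In~\cite{CLL15}, the group of type $\aff A_{r-1}$ is generated by the $t_i$
together with finitely many generators fixed by the shift $t_i\mapsto t_{i+1}$.
Adjoining the shift gives the Artin group of type $\mathbf B_r$, which is the
group of $r$-string braids on an annulus.
The affine group is then the kernel of the winding number, so this kernel is
generated by the half twists of cyclically adjacent strings
(see also~\cite{KP02}).

\subsection{Semihyperbolic groups}

Following~\cite{AB95}, a group with a word metric $d$ over a finite generating
set is \emph{semihyperbolic} if it has a family of paths $\sigma_{x,y}(t)$,
$t=0,1,2,\ldots$, with the following properties.
\begin{enumerate}
\item The path $\sigma_{x,y}$ runs from $x$ to $y$ as a quasi-geodesic with
uniform constants, and then stays at $y$.
\item $\sigma_{gx,gy}=g\sigma_{x,y}$ for all $g,x,y$.
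\item The distances $d(\sigma_{x,y}(t),\sigma_{x',y'}(t))$ are uniformly
bounded for $d(x,x'),d(y,y')\le1$.
\end{enumerate}
Free groups of finite rank are semihyperbolic, and the class is closed under
direct products. Hence we assume from now on that $W$ is irreducible and $n\ge2$.

\subsection{Quasi-Garside groups and normal paths}

We refer to~\cite{DDGKM15} for this subsection.
Let $(G,G^+,\Delta)$ be a quasi-Garside group, and write $x\le y$ if
$x^{-1}y\in G^+$. This is a lattice order on $G$, and the chains in any given
interval have bounded length.
The order is preserved by left multiplications and by right multiplication
by $\Delta$. The elements $s$ with $1\le s\le\Delta$ are the \emph{simples}.
Put $\tau(g)=\Delta^{-1}g\Delta$ and $\sup(g)=\min\{j\mid g\le\Delta^j\}$.

For $x,y\in G$, let $m=-\sup(y^{-1}x)$, $m'=\sup(x^{-1}y)$ and
$$x_j=y\wedge x\Delta^j\qquad(j\in\Z).$$
The \emph{normal path} from $x$ to $y$ is the sequence $x_m,\ldots,x_{m'}$.
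It begins at $x\Delta^m$ and ends at $y$.
Its length $\ell(x,y)=m'-m$ is a left-invariant pseudometric.
Its \emph{factors} are the simples
$s_j=x_{j-1}^{-1}x_j=\Delta\wedge x_{j-1}^{-1}y$ for $m<j\le m'$,
and they are nontrivial.
\begin{itemize}
\item[$(N_1)$] The factors form a \emph{normal sequence}, that is,
$s_j^{-1}\Delta\wedge s_{j+1}=1$.
The product $g$ of any normal sequence of $e$ simples with nontrivial last
term has $\sup(g)=e$.
\item[$(N_2)$] A subpath of a normal path is the normal path between its ends.
The normal path from $y$ to $x$ consists of the $x_j\Delta^{-j}$ in reverse
order. The sequence of cosets $x_j\langle\Delta\rangle$ depends only on
$x\langle\Delta\rangle$ and $y\langle\Delta\rangle$.
\end{itemize}

\subsection{The Garside structure of McCammond and Sulway}

\subsubsection{The interval below a Coxeter element}
The facts recalled here are in~\cite{BM15}, \cite{MS17} and~\cite[\S\S2--3]{PS21}.
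Let $W$ act on the Euclidean space $E$, and fix a Coxeter element $w$.
It translates a unique line, its \emph{axis}, by a vector $\mu\ne0$.
Let $\rk$ denote reflection length, so that $\rk w=n+1$, and put
$$P_W=\{\,u\in W\mid \rk u+\rk(u^{-1}w)=n+1\,\}.$$
Divisibility in $P_W$ is defined by additivity of $\rk$; left and right
divisors coincide.

If $u\in P_W$ has a fixed point, then $\Fix(u)$ has codimension $\rk u$ and is
fixed pointwise by all divisors of $u$.
Such an element is called \emph{horizontal} if its linear part fixes $\mu$,
and \emph{vertical} otherwise.
The divisors of a horizontal element are horizontal.
If $u$ is vertical, then so are $u^{-1}w$ and $wu^{-1}$.

The mirrors of $W$ parallel to $\mu$ form an arrangement of type
$\aff A_{n_1-1}\times\cdots\times\aff A_{n_k-1}$, whose normals span $\mu^\perp$.
The axis lies in the interior of one closed chamber $\Pi$ of this arrangement,
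which is the product of a line and $k$ simplices.
The walls of the $i$-th simplex are permuted cyclically by $w$.
More precisely, $\Pi$ is defined by inequalities $\alpha_{i,j}\ge0$,
where $1\le i\le k$, $j\in\Z/n_i$, the affine functions $\alpha_{i,j}$ are
simple roots listed in the cyclic order of the diagram, and
$$\textstyle\sum_j\alpha_{i,j}=1,\qquad \alpha_{i,j}\circ w^{-1}=\alpha_{i,j+1}.$$
In particular $\alpha_{i,j}=1/n_i$ on the axis.
We omit $i$ when it is understood.
For integers $p\le q$, put $\alpha_{pq}=\alpha_p+\cdots+\alpha_{q-1}$ and
$\alpha_{qp}=-\alpha_{pq}$.
The horizontal reflections in $P_W$ are the reflections $r_{pq}$ in the
hyperplanes $\alpha_{pq}=0$, where $0<q-p<n_i$.

\begin{lemma}[{\cite[\S3]{PS21}}]\label{lem:axial}
Each horizontal or vertical element of $P_W$ fixes a vertex of a chamber
of $W$ whose interior meets the axis.
\end{lemma}

These vertices lie in $\Pi$, and they form finitely many
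$\langle w\rangle$-orbits.

\subsubsection{Annular braids}\label{sssec:annular}
Let $B_i$ be the Artin group of type $\mathbf B_{n_i}$, with its dual Garside
structure~\cite{BKL98,Bes03}.
We view its elements as braids of the points $\Z\subset\C$ that are invariant
under translation by $n_i$, and read products from left to right.
The simples correspond to the $n_i$-periodic noncrossing partitions of $\Z$,
ordered by refinement.
Draw the blocks as disjoint polygons in the lower half-plane.
In the corresponding braid, each point moves along its polygon to the
preceding point of the block, and the least point of a finite block moves along
the lowest side to the greatest point.

The Garside element $\Delta_i$ has the single block $\Z$.
The winding number $\nu_i\colon B_i\to\Z$ takes the value $1$ on the simples
having an infinite block, and $0$ on the other simples.

\subsubsection{The group $G$}

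\begin{theorem}[{\cite{MS17}; see also \cite[\S2]{PS21}}]\label{thm:MS}
There is a quasi-Garside group $(G,G^+,\Delta)$ whose set of simples is a union
$P_W\cup P_F$, with $\Delta$ corresponding to $w$, such that the following hold.
\begin{enumerate}
\item Products in $P_W$ for which $\rk$ is additive remain valid in $G$.
The subgroup generated by $P_W$ is the Artin group $A$.
\item The simples outside $P_F$ are the vertical elements of $P_W$.
If $\Delta$ is a product of simples of which one is vertical,
then they all lie in $P_W$, and they form a factorization of $w$ for which
$\rk$ is additive.
\item The subgroup generated by $P_F$ is $F=B_1\times\cdots\times B_k$.
The set $P_F$ is the product of the sets of simples of the $B_i$,
and $\Delta=\Delta_1\cdots\Delta_k$.
The reflection $r_{pq}$ is the simple whose nontrivial blocks are the
translates of $\{p,q\}$.
\end{enumerate}
\end{theorem}

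We call the elements of $P_F$ \emph{flat}, and regard the $\nu_i$ as
homomorphisms on $F$. They vanish on horizontal simples.
By (2), \emph{a flat divisor of a vertical simple is horizontal.}
Likewise, if a flat simple $v$ has a vertical divisor, then $v^{-1}\Delta$ is
horizontal, so that $\nu_i(v)=1$ for all $i$.

\section{Heights and twisting}\label{sec:height}

\subsection{Heights of vertical simples}

Fix a point $o$ on the axis, and put
$\eta(\xi)=\langle\xi-o,\mu\rangle/|\mu|^2$ for $\xi\in E$.
For a vertical simple $a$, let
$$X(a)=\Fix(wa^{-1})\cap\Pi .$$
This closed convex set is nonempty by Lemma~\ref{lem:axial}.
It contains no ray parallel to $\mu$, hence it is compact.
If $a$ divides a vertical simple $b$, then $wb^{-1}$ divides $wa^{-1}$,
and so $X(a)\subset X(b)$.

\begin{definition}
The \emph{height} $h(a)$ of a vertical simple $a$ is the minimum of $\eta$ on $X(a)$.
\end{definition}

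\begin{lemma}\label{lem:height}
Let $a$ and $b$ be vertical simples.
\begin{enumerate}
\item $h(\tau(a))=h(a)-1$, and only finitely many vertical simples have their
height in a given bounded interval.
\item $\eta\approx h(a)$ on $X(a)$, and $h(a^{-1}\Delta)\approx h(a)$.
\item If $a\le b$, then $h(a)\approx h(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $X(\tau(a))=w^{-1}X(a)$ and $\eta\circ w^{-1}=\eta-1$.
Since vertex stabilizers in $W$ are finite, Lemma~\ref{lem:axial} shows that the
vertical simples form finitely many $\tau$-orbits.
This gives (1) and (2). Statement (3) follows from (2) and $X(a)\subset X(b)$.
\end{proof}

Some power $\tau^N$, $N>0$, fixes the finite set $P_F$ pointwise, and it fixes no
vertical simple. By uniqueness of normal forms, $F$ is the fixed subgroup of
$\tau^N$. Therefore $F$ is a sublattice of $G$, the monoid $F^+=F\cap G^+$ is
generated by $P_F$, and the lattice operations of $F$ are computed
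componentwise.

By Lemma~\ref{lem:height}(1), the group $G$ is generated by the finite set
$$S=P_F\cup\{\,a\text{ vertical}\mid 0\le h(a)<1\,\}.$$
Let $d$ be the corresponding word metric.

If $a$ is simple and $v\in G^+$, then $v^{-1}(v\vee a)$ is simple, because
$v\vee a\le v\Delta$. The next proposition describes its height.
The essential feature is that the error does not grow with $v$.

\begin{proposition}\label{prop:drift}
There is a homogeneous quasimorphism $\varphi\colon F\to\R$ with
$\varphi(\Delta)=1$ and with the following property.
If $v\in F^+$, and if both $a$ and $a'=v^{-1}(v\vee a)$ are vertical simples, then
$$\varphi(v)+h(a')\approx h(a).$$
\end{proposition}

We give the proof in \S\ref{ssec:drift}, after deriving its consequences.

\subsection{The twisting function}\label{ssec:twist}

For $x\in G$, let $\pi(x)$ be the greatest element of $F$ below $x$.
It exists because $F$ is a sublattice containing $\langle\Delta\rangle$
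and intervals contain no infinite chains.
The map $\pi$ preserves the order, and for $f\in F$ we have
$$\pi(fx)=f\pi(x),\qquad \pi(x\Delta)=\pi(x)\Delta,\qquad
\pi(x\wedge y)=\pi(x)\wedge\pi(y).$$
If $x\notin F$, then $a_x=\Delta\wedge\pi(x)^{-1}x$ is nontrivial.
By maximality of $\pi(x)$, every simple $a$ with $1\ne a\le a_x$ is vertical.

\begin{definition}
The \emph{twisting function} $\theta\colon G\to\R$ is given by
$$\theta(x)=\begin{cases}\varphi(x)&\text{if }x\in F,\\
\varphi(\pi(x))+h(a_x)&\text{if }x\notin F.\end{cases}$$
A \emph{witness} for $x\notin F$ is a pair $(f,a)$, where $f\in F$ and $a$ is a
vertical simple, such that $fa\le x$ and $fa\not\le\pi(x)$.
For example, $(\pi(x),a_x)$ is a witness.
\end{definition}

\begin{lemma}\label{lem:theta}
Let $f\in F$ and $x\in G$. Let $s$ be a simple and $a$ a vertical simple.
\begin{enumerate}
\item If $(f,a)$ is a witness for $x$, then $\theta(x)\approx\varphi(f)+h(a)$.
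\item $\theta(fx)\approx\varphi(f)+\theta(x)$.
If $x\notin F$, then $\theta(x\Delta^j)\approx\theta(x)$ for all $j\in\Z$.
\item $\theta(a)\approx h(a)\approx\theta(a^{-1})$.
\item If $x,xs\notin F$, then $\theta(x)\approx\theta(xs)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1)\ \ Put $v=f^{-1}\pi(x)\in F^+$ and $a'=v^{-1}(v\vee a)$.
Then $\pi(x)a'=\pi(x)\vee fa$, so $1\ne a'\le a_x$. Hence $a'$ is vertical.
By Proposition~\ref{prop:drift} and Lemma~\ref{lem:height}(3),
$$\varphi(f)+h(a)\approx\varphi(f)+\varphi(v)+h(a')
\approx\varphi(\pi(x))+h(a_x).$$

(2)\ \ This follows from $a_{fx}=a_x$, $a_{x\Delta^j}=\tau^j(a_x)$ and
$\varphi(\Delta^j)=j$.

(3)\ \ The pair $(1,a)$ is a witness for $a$.
Moreover $\theta(a^{-1})\approx\theta(a^{-1}\Delta)\approx h(a^{-1}\Delta)\approx h(a)$.

(4)\ \ Put $y=xs$, so that $x\le y\le x\Delta$.
Then $v=\pi(x)^{-1}\pi(y)$ is a flat simple.
If $a_x\not\le v$, then $(\pi(x),a_x)$ is a witness for $y$.
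If $va_y\not\le\Delta$, then $(\pi(y),a_y)$ is a witness for $x\Delta$.
In either case we are done by (1) and (2).
In the remaining case, $v$ divides the vertical simple $va_y$, so it is
horizontal. This contradicts $a_x\le v$.
\end{proof}

\begin{proposition}\label{prop:bgi}
If the normal path from $x$ to $y$ does not meet $F$, then
$\theta(x)\approx\theta(y)$.
\end{proposition}

\begin{proof}
Let $f=\pi(x_j)$ and $a=a_{x_j}$.
Since $f=\pi(y)\wedge\pi(x\Delta^j)$ and $fa\not\le f$,
the pair $(f,a)$ is a witness for $y$ or for $x\Delta^j$.
Thus, for each $j$, either $\theta(x_j)\approx\theta(x)$ or
$\theta(x_j)\approx\theta(y)$.
The first alternative holds at $j=m$ and the second at $j=m'$.
So there are equal or consecutive vertices at which the two alternatives hold,
and Lemma~\ref{lem:theta}(4) applies to them.
\end{proof}

We call the left cosets of $F$ \emph{sheets}.
A sheet is a sublattice stable under right multiplication by $\Delta$,
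so it contains the normal path between any two of its points.
By $(N_2)$, a normal path meets each sheet in an interval of indices.
Hence the sheets that it meets are linearly ordered.

For a sheet $Y=gF$, put $\pi_Y(x)=g\pi(g^{-1}x)$, which does not depend on $g$,
and
$$d_Y(x,y)=\sup_{g\in Y}\,|\theta(g^{-1}x)-\theta(g^{-1}y)|.$$
By Lemma~\ref{lem:theta}(2), each $g\in Y$ gives this supremum up to a bounded
error. The function $d_Y$ is a pseudometric, and $d_{gY}(gx,gy)=d_Y(x,y)$ for
all $g\in G$. For subsets $U,V\subset G$, let $d_Y(U,V)$ denote the supremum of
$d_Y$ on $U\times V$.

\begin{corollary}\label{cor:K}
There is a constant $K$, exceeding the defect of $\varphi$ by at least $1$, such
that the following hold for all sheets $Y,Y'$ and all $x,y\in G$.
\begin{enumerate}
\item If $d(x,y)\le1$, then $d_Y(x,y)\le K$.
\item If the normal path from $x$ to $y$ does not meet $Y$, then $d_Y(x,y)\le K$.
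\item If this path meets $Y$ before $Y'\neq Y$, then $d_Y(Y',y)\le K$ and
$d_{Y'}(x,Y)\le K$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), it suffices to show $\theta(x)\approx\theta(xs)$ for $s\in S$.
This is clear if both elements are in $F$.
It follows from Lemma~\ref{lem:theta}(2,3) if exactly one is, and from
Lemma~\ref{lem:theta}(4) if neither is.
Statement (2) is Proposition~\ref{prop:bgi}.
For the first inequality in (3), apply that proposition to the normal paths
inside $Y'$ and to a subpath from $Y'$ to $y$. The second is similar.
\end{proof}

The last lemma of this subsection locates the point where a normal path leaves
a sheet.

\begin{lemma}\label{lem:exit}
Suppose that the normal path from $x$ to $y$ meets the sheet $Y$ in
$x_e,\ldots,x_l$. Then $\pi_Y(y)=x_lv$ and $\pi_Y(x)=x_e\Delta^{-e}v'$,
where $v$ and $v'$ are products of horizontal simples.
\end{lemma}

\begin{proof}
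By $(N_2)$, it suffices to prove the first equality.
If $y\in Y$, then $v=1$. Otherwise $g=x_l^{-1}y$ is positive and
$a=g\wedge\Delta$ is vertical. We show, by induction on the length of
$\pi(g)\in F^+$, that these two conditions force $\pi(g)$ to be a product of
horizontal simples.

If $\pi(g)\ne1$, then $f=\pi(g)\wedge\Delta$ is a nontrivial flat divisor of $a$,
hence horizontal. Put $b=f^{-1}g\wedge\Delta$.
Since $a=fb\wedge\Delta$ is not in $F$, the simple $b$ is vertical.
So the induction hypothesis applies to $f^{-1}g$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:drift}}\label{ssec:drift}

For $\xi\in\Pi$ and each $i$, we regard the numbers $\alpha_{i,j}(\xi)$ as a
periodic distribution of mass on $\Z$, with mass $1$ in each period.
For a horizontal reflection $r_{pq}\in B_i$, let $\psi_{pq}\colon\Z\to\Z$ be the
map which commutes with translation by $n_i$, sends $p,\ldots,q$ to $q$,
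and fixes the other residues. We first show that $r_{pq}$ moves mass by
$\psi_{pq}$, and that $\eta$ records the mean displacement.

\begin{lemma}\label{lem:chord}
Let $b$ be a vertical simple with $r_{pq}\le b$, and let $\xi\in X(b)$.
If $p\le j<q$ and $\alpha_j(\xi)>0$, then $\alpha_{jq}$ vanishes on $\Fix(b)$.
\end{lemma}

\begin{proof}
This is clear for $j=p$, so assume $p<j<q$. We compute in $W$.
Put $J=\{p+1,\ldots,q\}$ and $H=wr_{pq}$.
The isometry $H$ permutes the functions $\alpha_{cd}$, $c,d\in J$, according to
the cycle $(p+1\ \ p+2\ \cdots\ q)$.
As a simple, $H$ is flat. The blocks of its $i$-th component are the translates
of $J$ and one infinite block.

\begin{claim}{Claim}
A reflection $\rho\le H$ either equals $r_{cd}$ with $c,d\in J$, or preserves
each function $\alpha_{cd}$ with $c,d\in J$.
\end{claim}

For horizontal $\rho$, this follows from the description of the blocks.
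Suppose that $\rho$ is vertical, and take $\zeta\in X(\rho)$.
Since $r_{pq}$ divides $\rho^{-1}w$, its conjugate $r_{p+1,q+1}$ divides
$w\rho^{-1}$ and therefore fixes $\zeta$.
Thus $\sum_{c\in J}\alpha_c(\zeta)=0$, and every term vanishes because
$\zeta\in\Pi$. As $\rho\zeta=w^{-1}\zeta$, the nonzero vector
$\zeta-w^{-1}\zeta$ is normal to the mirror of $\rho$. For $c,c+1\in J$ we get
$$\langle\nabla\alpha_c,\zeta-w^{-1}\zeta\rangle
=\alpha_c(\zeta)-\alpha_{c+1}(\zeta)=0 .$$
This proves the claim.

Write $H=uu'$, where $u=wb^{-1}$ and $u'=br_{pq}$, and choose shortest
factorizations of $u$ and $u'$ into reflections.
All these reflections divide $H$.
By the claim, $u$ and $u'$ induce permutations of $J$ whose product is the cycle
above. The reflections in $u$ fix $\xi$, so none of them is $r_{cd}$ with
$c\le j<d$. Hence $u$ preserves the sets $\{p+1,\ldots,j\}$ and $\{j+1,\ldots,q\}$.

It follows that $j$ and $q$ are the only elements which $u'=u^{-1}H$ sends from
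one of these sets to the other. They must then lie in the same cycle of $u'$.
So $\alpha_{jq}$ is a signed sum of functions $\alpha_{cd}$ such that $r_{cd}$
occurs in $u'$. Since $u'$ divides $b$, these functions vanish on $\Fix(b)$.
\end{proof}

\begin{lemma}\label{lem:mass}
There are constants $c_1,\ldots,c_k$ with the following property.
Let $b$ be a vertical simple, let $r_{pq}\in B_i$ divide $b$, and let
$\xi\in X(b)$. Then there is $\xi'\in X(r_{pq}^{-1}b)$ such that
\begin{enumerate}
\item the $i$-th distribution of $\xi'$ is the image of that of $\xi$ under
$\psi_{pq}$, and the other distributions are unchanged;
\item $\eta(\xi')-\eta(\xi)=c_i\sum_{p\le j<q}\alpha_j(\xi)\,(q-j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\zeta\in E$, consider the affine function
$$\lambda_\zeta(z)=\tfrac12\bigl(|z-w^{-1}\zeta|^2-|z-\zeta|^2\bigr).$$
Its gradient is $\zeta-w^{-1}\zeta$. Hence, in every component,
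\begin{equation}\label{eq:lambda}
\langle\nabla\lambda_\zeta,\mu\rangle=|\mu|^2,\quad
\langle\nabla\lambda_\zeta,\nabla\alpha_c\rangle
=\alpha_c(\zeta)-\alpha_{c+1}(\zeta),\quad
\lambda_\zeta(o)=|\mu|^2\bigl(\tfrac12-\eta(\zeta)\bigr).
\end{equation}
So $\zeta\mapsto\lambda_\zeta$ is an affine bijection from $E$ onto the space of
affine functions satisfying the first equation.
If $\zeta\in\Fix(wb^{-1})$, then $w^{-1}\zeta=b^{-1}\zeta$, and therefore
$\lambda_\zeta$ vanishes on $\Fix(b)$.
The converse also holds, since both conditions define affine subspaces of
dimension $\rk b-1$.

Put $\kappa_i=2/|\nabla\alpha_{i,0}|^2$, and define $\xi'$ by
$$\lambda_{\xi'}=\lambda_\xi-\kappa_i\sum_{p\le j<q}\alpha_j(\xi)\,\alpha_{jq}.$$
By Lemma~\ref{lem:chord}, this function vanishes on $\Fix(b)$.
Hence $\xi'\in\Fix(wb^{-1})$. With indices modulo $n_i$, we have
$$\kappa_i\langle\nabla\alpha_{jq},\nabla\alpha_c\rangle
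=(\delta_{c,j}-\delta_{c,q})-(\delta_{c+1,j}-\delta_{c+1,q}).$$
Together with \eqref{eq:lambda} and $\sum_c\alpha_c=1$, this gives (1).
Since $\alpha_{jq}(o)=(q-j)/n_i$, we obtain (2) with $c_i=\kappa_i/(n_i|\mu|^2)$.
By (1), the point $\xi'$ lies in $\Pi$ and is fixed by $r_{pq}$.
So it is fixed by $wb^{-1}r_{pq}$, that is, $\xi'\in X(r_{pq}^{-1}b)$.
\end{proof}

Next we compare the maps $\psi_{pq}$ with an action of the whole group $B_i$.
This is the Nielsen--Thurston action; see~\cite{SW00}.

\begin{lemma}\label{lem:rot}
There is a homogeneous quasimorphism $\varphi_i\colon B_i\to\R$ with the
following property. Let $v=r_{p_1q_1}\cdots r_{p_eq_e}\in B_i$, and put
$\Psi=\psi_{p_eq_e}\circ\cdots\circ\psi_{p_1q_1}$.
Then $\Psi(j)-j\approx\varphi_i(v)$ for all $j\in\Z$.
\end{lemma}

\begin{proof}
Represent braids by homeomorphisms of $\C\setminus\Z$ which commute with
translation by $n_i$ and are the identity outside a horizontal strip.
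The quotient of $\C\setminus\Z$ by this translation is a hyperbolic surface of
finite area. In its universal cover, put a lift of the lower cusp at $\infty$.
Lift each homeomorphism so that it is the identity near this lift of the cusp.
The boundary extensions give a right action of $B_i$ on
$\partial\mathbb H^2\setminus\{\infty\}\cong\R$ by increasing homeomorphisms.

Choose the coordinate on $\R$ so that translation by $1$ in $\C$ acts as
$t\mapsto t+1$, and so that the vertical ray coming from below to the puncture
$j$ lifts to a line from $\infty$ to $j$.
The vertical line through $j+\frac12$ then lifts to a line from $\infty$ to a
point $j^*\in(j,j+1)$.
The action commutes with $t\mapsto t+n_i$. Its translation number $\varphi_i$ is
therefore a homogeneous quasimorphism, and $|t\cdot g-t-\varphi_i(g)|\le n_i$ for
all $t\in\R$ and $g\in B_i$.

In the half twist $r_{pq}$, the point $p$ travels to $q$ below all the other
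points. So the ray to $p$ is carried to the ray to $q$, that is,
$p\cdot r_{pq}=q$. The vertical rays and lines which miss the support are fixed.
Thus $r_{pq}$ maps $[p,q^*]$ onto $[q,q^*]$, and it preserves $[j,j^*]$ for
$q<j<p+n_i$. In all cases it maps $[j,j^*]$ into
$[\psi_{pq}(j),\psi_{pq}(j)^*]$.
By induction, $|j\cdot v-\Psi(j)|<1$, and the lemma follows.
\end{proof}

\begin{proof}[End of proof of Proposition~\ref{prop:drift}]
Put $\varphi=c_0\nu_1-\sum_{i=1}^kc_i\varphi_i$, where $c_0$ is chosen so that
$\varphi(\Delta)=1$.

Write $v=f_1\cdots f_e$ as a product of atoms of $F^+$. Let $a_0=a$, and put
$$b_t=f_t\vee a_{t-1},\qquad a_t=f_t^{-1}b_t\qquad(1\le t\le e).$$
Then $f_1\cdots f_ta_t=(f_1\cdots f_t)\vee a$, so $a_e=a'$.
If some $a_t$ were flat, then all the later ones would be flat.
Hence all the $a_t$ and $b_t$ are vertical, and each $f_t$ is a horizontal
reflection. In particular $\nu_1(v)=0$.

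Choose $\xi_0\in X(a)$. Since $X(a_{t-1})\subset X(b_t)$, Lemma~\ref{lem:mass}
gives successively points $\xi_t\in X(a_t)$.
Let $\Psi_i$ be the composite of the maps $\psi_{pq}$ belonging to those $f_t$
which lie in $B_i$. Adding up the mean displacements gives the exact equality
$$\eta(\xi_e)-\eta(\xi_0)
=\sum_{i=1}^kc_i\sum_{j=1}^{n_i}\alpha_{i,j}(\xi_0)\,\bigl(\Psi_i(j)-j\bigr).$$
Each inner sum is a convex combination. By Lemmas~\ref{lem:height}(2)
and~\ref{lem:rot}, we conclude that
$h(a')-h(a)\approx\sum_ic_i\varphi_i(v)=-\varphi(v)$.
\end{proof}

\section{A bicombing of the quasi-Garside group}\label{sec:comb}

\begin{theorem}\label{thm:G}
The group $G$ is semihyperbolic.
\end{theorem}

We construct the paths in \S\ref{ssec:paths} and parametrize them in
\S\ref{ssec:clock}. The proof is completed in \S\ref{ssec:PfG}.

\subsection{Inserting twists into normal paths}\label{ssec:paths}

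Fix $x,y\in G$. For each vertex $x_j$ of the normal path, put
$$x_j^-=x_j\Delta^{\lfloor\theta(x_j^{-1}x)\rfloor},\qquad
x_j^+=x_j\Delta^{\lfloor\theta(x_j^{-1}y)\rfloor}.$$
Notice that $x_m^-=x$ and $x_{m'}^+=y$. For a sheet $Y$, define
$$j(Y)=\nu_1\bigl(\pi_Y(x)^{-1}\pi_Y(y)\bigr).$$
If the normal path meets $Y$ in $x_e,\ldots,x_l$, then
$j(Y)=e+\nu_1(s_{e+1}\cdots s_l)$ by Lemma~\ref{lem:exit}.
Hence $e\le j(Y)\le l$.

\begin{definition}
The path $\gamma(x,y)$ from $x$ to $y$ is obtained from the normal path by
replacing each such portion $x_e,\ldots,x_l$ with
$$x_e^-,\ x_{e+1}^-,\ \ldots,\ x_{j(Y)}^-,\ \ldots,\ x_{j(Y)}^+,\ \ldots,\
x_{l-1}^+,\ x_l^+ .$$
Here we go from $x_{j(Y)}^-$ to $x_{j(Y)}^+$ by repeating one of the steps
$\Delta$ and $\Delta^{-1}$. This part is called the \emph{twist of $Y$}.
A point of $\gamma(x,y)$ has \emph{index} $j$ if it lies in
$x_j\langle\Delta\rangle$.
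\end{definition}

The construction commutes with left multiplication by $G$.

\begin{lemma}\label{lem:position}
Let $z$ be a point of $\gamma(x,y)$, and let $Y$ be a sheet.
\begin{enumerate}
\item If $Y$ is not met, or if $z$ comes before the twist of $Y$, then
$d_Y(x,z)\approx0$. If $z$ comes after the twist of $Y$, then $d_Y(z,y)\approx0$.
\item The twist of $Y$ has $\approx d_Y(x,y)$ steps.
If $z$ is reached after $t$ of them, then $d_Y(x,z)\approx t$.
\item The steps of $\gamma(x,y)$ belong to a finite subset of $G$ which does not
depend on $x$ and $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $z\notin Y$, statement (1) follows from $(N_2)$ and Corollary~\ref{cor:K}(2).
For $z=x_j\Delta^t\in Y$, we have $\theta(x_j^{-1}z)=t$, so (1) and (2) follow
from the definition of $x_j^\pm$.

A step outside the twists has the form
$\Delta^{-t}s\Delta^{t'}=\tau^t(s)\Delta^{t'-t}$, where $s=s_{j+1}$.
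If $s$ is flat, then $t\approx t'$ by Lemma~\ref{lem:theta}(2).
If $s$ is vertical, then Proposition~\ref{prop:bgi} and
Lemma~\ref{lem:theta}(3) give
$$t\approx\theta(x_j^{-1}y)\approx\theta(s)\approx h(s)\approx\theta(s^{-1})
\approx\theta(x_{j+1}^{-1}x)\approx t'.$$
So $h(\tau^t(s))\approx0$, and (3) follows from Lemma~\ref{lem:height}(1).
\end{proof}

Counting the steps of $\gamma(x,y)$, we find a constant $C$ such that
\begin{equation}\label{eq:upper}
d(x,y)\le C\Bigl(1+\ell(x,y)+\sum_Yd_Y(x,y)\Bigr),
\end{equation}
where $Y$ runs over the sheets met by the normal path.
There are at most $\ell(x,y)+1$ such sheets.

\subsection{Parametrization of the paths}\label{ssec:clock}

When $y$ moves by one generator, each term of the sum in \eqref{eq:upper} may
change. We replace this sum by one in which only two terms depend on $x$ and $y$.

\begin{definition}
A \emph{chain} for $(x,y)$ is a subsequence $Y_1,\ldots,Y_e$, possibly empty, of
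the sequence of sheets met by the normal path from $x$ to $y$.
With $Y_0=\{x\}$ and $Y_{e+1}=\{y\}$, its \emph{weight} is
$$\sum_{t=1}^e\bigl(d_{Y_t}(Y_{t-1},Y_{t+1})-12K\bigr).$$
Let $T_0(x,y)$ be the largest weight of a chain.
A sheet $Y$ is \emph{large} for $(x,y)$ if $d_Y(x,y)>5K$.
Two elements $x,x'$ are \emph{close} if $d_Y(x,x')\le K$ for all sheets $Y$.
\end{definition}

\begin{lemma}\label{lem:close}
Let $x'$ be close to $x$, and let $y'$ be close to $y$.
\begin{enumerate}
\item The large sheets for $(x,y)$ are met, in the same order, by the normal
paths from $x$ to $y$ and from $x'$ to $y'$.
\item $|T_0(x,y)-T_0(x',y')|\le2K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1)\ \ A large sheet $Y$ has $d_Y(x',y')>3K$, so both paths meet it.
Suppose that $Y$ comes before $Y'$ on the first path and after $Y'$ on the second.
Then Corollary~\ref{cor:K}(3) gives the contradiction
$$d_Y(x,y)\le d_Y(x,x')+d_Y(x',Y')+d_Y(Y',y)\le3K.$$

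(2)\ \ By Corollary~\ref{cor:K}(3), a sheet which is not large contributes at most
$5K+2K-12K=-5K$ to the weight of a chain. Deleting it changes each neighbouring
term by at most $2K$, hence increases the weight.
So a chain of largest weight consists of large sheets.
By (1) it is also a chain for $(x',y')$.
Its weight changes only through $Y_0$ and $Y_{e+1}$, hence by at most $2K$.
The assertion follows by symmetry.
\end{proof}

In particular, $T_0$ is Lipschitz in both variables with respect to $d$.

\begin{proposition}\label{prop:clock}
There are constants $M,C>0$ such that the function $T=M\ell+T_0$ has the following
property. If $z'$ comes $t$ steps after $z$ on $\gamma(x,y)$, then
$$T(x,z')-T(x,z)\ge t-C.$$
\end{proposition}

\begin{proof}
First let $z$ and $z'$ lie in the twist of one sheet $Y$.
By $(N_2)$, the pairs $(x,z)$ and $(x,z')$ have the same chains, and $Y$ is the
last sheet for both. Take a chain of largest weight for $(x,z)$, and append $Y$
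if it is absent. This loses at most $12K$.
Replacing $z$ by $z'$ now changes only the last term. By Corollary~\ref{cor:K}(3),
$$T_0(x,z')-T_0(x,z)\ge d_Y(x,z')-d_Y(x,z)-14K.$$
By Lemma~\ref{lem:position}(2), the right side is at least $t-C$ for some
constant $C$.

Each step outside the twists increases $\ell(x,\cdot)$ by $1$.
By Lemma~\ref{lem:position}(3), we may enlarge $C$ so that such a step changes
$T_0(x,\cdot)$ by at most $C$.
A subpath with $e$ of these steps meets at most $e+1$ twists.
Hence $M=2C+1$ has the required property.
\end{proof}

The function $T$ is left-invariant and Lipschitz, and $T(x,x)=0$.
By Proposition~\ref{prop:clock} and Lemma~\ref{lem:position}(3), there is a
constant $C$ such that, for all points $z,z'$ of $\gamma(x,y)$,
\begin{equation}\label{eq:clock}
C^{-1}|T(x,z)-T(x,z')|\le d(z,z')\le C|T(x,z)-T(x,z')|+C .
\end{equation}
Moreover, $\gamma(x,y)$ has at most $Cd(x,y)+C$ steps.

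\subsection{Proof of Theorem~\ref{thm:G}}\label{ssec:PfG}

For an integer $t$ with $0\le t\le T(x,y)$, let $\sigma_{x,y}(t)$ be the first
point $z$ of $\gamma(x,y)$ such that $T(x,z)\ge t$.
For larger $t$, put $\sigma_{x,y}(t)=y$. Then
\begin{equation}\label{eq:time}
T(x,\sigma_{x,y}(t))\approx\min\{t,T(x,y)\}.
\end{equation}
These paths are equivariant, and they are uniform quasi-geodesics by
\eqref{eq:clock}. Now suppose that $d(x,x')\le1$ and $d(y,y')\le1$.

\begin{claim}{Claim}
Every point $z$ of $\gamma(x,y)$ is at bounded distance from a point $z'$ of
$\gamma(x',y')$.
\end{claim}

\begin{proof}[Proof of Claim]
We have $x\Delta^{-1}\le x'\le x\Delta$ and $y\Delta^{-1}\le y'\le y\Delta$.
Hence $x'_j=y'\wedge x'\Delta^j$ satisfies $x_j\Delta^{-1}\le x'_j\le x_j\Delta$,
and so $\ell(x_j,x'_j)\le2$.
The numbers $m$, $m'$ and $j(Y)$ also change by at most $2$ when we pass to
$(x',y')$, because $\pi_Y$ and $\nu_1$ preserve the order.
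By Lemma~\ref{lem:close}, both paths contain the twists of the large sheets for
$(x,y)$, in the same order.

Suppose that $z$ lies in the twist of a large sheet $Y=gF$.
Up to bounded errors, $\theta(g^{-1}\,\cdot\,)$ runs along this twist through the
interval between $\theta(g^{-1}x)$ and $\theta(g^{-1}y)$.
The same holds for the twist of $Y$ in $\gamma(x',y')$.
We choose $z'$ in the latter with $d_Y(z,z')\approx0$.

Otherwise $z$ lies in one of the portions into which the twists of the large
sheets cut $\gamma(x,y)$. We choose $z'$ in the corresponding portion of
$\gamma(x',y')$, ends included, with index differing from that of $z$ by at
most $2$.

In both cases $\ell(z,z')$ is bounded. By Lemma~\ref{lem:position}, so is
$d_Y(z,z')$ for every sheet $Y$. Indeed, if $Y$ is large, then $z$ and $z'$ are
either matched within its twists or on the same side of them.
If $Y$ is not large, then $d_Y(x,z)$ and $d_Y(x',z')$ are both bounded.
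The claim follows from \eqref{eq:upper}.
\end{proof}

Apply the claim to $z=\sigma_{x,y}(t)$. Since $T$ is Lipschitz, \eqref{eq:time}
gives
$$T(x',z')\approx T(x,z)\approx T(x',\sigma_{x',y'}(t)).$$
By \eqref{eq:clock}, the distance from $z'$ to $\sigma_{x',y'}(t)$ is bounded.
This proves Theorem~\ref{thm:G}. \qed

\section{The Artin group and applications}\label{sec:Artin}

When $k\ge2$, a normal path between elements of $A$ may go far from $A$,
because the $k$ winding numbers can drift apart inside a sheet.
We bring the path back by making them equal.

\subsection{Balancing the winding numbers}

Let $\omega\colon F\to\Z^k/\Z(1,\ldots,1)$ be induced by $(\nu_1,\ldots,\nu_k)$.
By \S\ref{ssec:model}, its kernel is generated by $\Delta$ and horizontal
reflections. Hence $\ker\omega\subset A$.
The set $AF$ is the union of the sheets that meet $A$.

\begin{lemma}\label{lem:AF}
We have $A\cap F=\ker\omega$. If $x,y\in AF$, then the normal path from $x$ to $y$
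lies in $AF$, and both ends of each vertical factor lie in $A$.
\end{lemma}

\begin{proof}
Let $g'=gs$, where $g\in G$ and $s$ is simple. We claim that
$\omega(\pi(g))=\omega(\pi(g'))$, except possibly when $g,g'\in F$.

If $g,g'\notin F$, consider the flat simple $v=\pi(g)^{-1}\pi(g')$.
Either $a_g\le v$, or $v^{-1}(v\vee a_g)$ is a nontrivial left divisor of $a_{g'}$,
in which case $v$ divides the vertical simple $v\vee a_g$.
In both cases $\omega(v)=0$.
If $g\in F$ and $g'\notin F$, then $g^{-1}\pi(g')$ is a flat divisor of the
vertical simple $s$, so it is horizontal.
If $g\notin F$ and $g'\in F$, apply the previous case to $g'$ and $g\Delta$.
This proves the claim.

It follows that $\omega\circ\pi$ is constant on each sheet other than $F$.
It also vanishes on $A$, because $A$ is generated by horizontal and vertical
reflections. Thus $A\cap F=\ker\omega$, and $\pi(y)\in A$ for all
$y\in AF\setminus F$.

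By translation, $\pi_Y(y)\in A$ whenever $Y\subset AF$ is a sheet and
$y\in AF\setminus Y$. By Lemma~\ref{lem:exit}, the last vertex $x_l$ of the normal
path in such a sheet lies in $A$. Since $s_{l+1}$ is vertical, $x_{l+1}$ lies in
$A$ as well. The lemma follows by induction along the path.
\end{proof}

Let $Z=\langle\Delta_1,\ldots,\Delta_k\rangle\cong\Z^k$.
The restriction of $\varphi$ to $Z$ is a homomorphism, and
$Z\cap\ker\omega=\langle\Delta\rangle$.
So for $f\in F$ there is a unique $c(f)\in Z$ with $\omega(c(f))=-\omega(f)$ and
$0\le\varphi(c(f))<1$. Define
$$R\colon AF\to A,\qquad R(gf)=gf\,c(f)\qquad(g\in A,\ f\in F).$$
By Lemma~\ref{lem:AF}, this map is well defined. It is $A$-equivariant, and it is
the identity on $A$. Let $d_A$ be a word metric on $A$ over a finite generating set.

\begin{lemma}\label{lem:R}
There is a constant $C$ such that $d_A(R(x),R(y))\le Cd(x,y)+C$ for all
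$x,y\in AF$. Moreover, $R(x)$ is close to $x$.
\end{lemma}

\begin{proof}
The path $\gamma(x,y)$ lies in $AF$, and its number of steps is linearly bounded
in $d(x,y)$. By Lemma~\ref{lem:AF}, each step either has both ends in $A$ or stays
in one sheet. The steps of the first kind belong to a finite subset of $A$.
A step $s$ of the second kind, from $gf$ to $gfs$, is changed by $R$ into
$$\bigl(c(f)^{-1}s\,c(f)\bigr)\cdot\bigl(c(f)^{-1}c(fs)\bigr).$$
The first factor lies in a finite set, because conjugation by $Z$ permutes the
finite set $P_F$. The second lies in a finite set, because its images under
$\omega$ and $\varphi$ are bounded. This proves the inequality.

For $Y\ne xF$, we have $d_Y(x,R(x))\le K$ by Corollary~\ref{cor:K}(2).
For $Y=xF$, this distance is at most $1$ plus the defect of $\varphi$.
\end{proof}

The image of a quasi-geodesic under a Lipschitz retraction need not be a
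quasi-geodesic. The next proposition shows that $R$ does not shorten our paths.

\begin{proposition}\label{prop:noshort}
Let $x,y\in A$, and let $z,z'$ be points of $\gamma(x,y)$.
Then $\ell(R(z),R(z'))\ge\ell(z,z')$.
\end{proposition}

\begin{proof}
For $u=gf$ with $g\in A$ and $f\in F$, put
$$\bar u=u\prod_{i}\Delta_i^{\,\nu-\nu_i(f)},\qquad\text{where }\nu=\min_i\nu_i(f).$$
This element does not depend on the decomposition of $u$. It satisfies
$\bar u\le u$ and $\bar u\in R(u)\langle\Delta\rangle$, and
$\overline{u\Delta}=\bar u\Delta$.
So we must show that $\ell(\bar x_j,\bar x_l)\ge l-j$ for $m\le j<l\le m'$.

\begin{claim}{Claim}
$\bar x_l\not\le x_j\Delta^{l-j-1}$.
\end{claim}

If $x_l\in A$, the claim is $(N_1)$. Suppose that $x_l\notin A$.
By Lemma~\ref{lem:AF}, the first vertex $x_e$ and the last vertex of the normal
path in the sheet of $x_l$ both lie in $A$. In particular $e<l$.
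Choose $i$ such that $\nu_i(x_e^{-1}x_l)$ is minimal.
For a flat simple $s$, denote its $i$-th component by $s^{(i)}$.

We first observe that $s_l^{(i)}\ne1$. Otherwise, by normality, all the later
factors in this sheet would have trivial $i$-th component.
The $k$ winding numbers are nondecreasing along the sheet, and they agree at its
last vertex. They would then agree at $x_l$, contrary to $x_l\notin A$.

Put $t=\max\{e,j\}<l$ and $u=x_ts_{t+1}^{(i)}\cdots s_l^{(i)}$. The sequence
$$s_{j+1},\ \ldots,\ s_t,\ s_{t+1}^{(i)},\ \ldots,\ s_l^{(i)}$$
is normal, because $s_{t+1}^{(i)}\le s_{t+1}$ and meets in $F$ are computed
componentwise. Hence $u\not\le x_j\Delta^{l-j-1}$ by $(N_1)$.
On the other hand, $x_t^{-1}u$ is the $i$-th component of $x_t^{-1}\bar x_l$, so
$u\le x_t\vee\bar x_l$. Since $x_t\le x_j\Delta^{l-j-1}$, the claim follows.

As $\bar x_j\le x_j$, the claim gives $\sup(\bar x_j^{-1}\bar x_l)\ge l-j$.
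Applied to the normal path from $y$ to $x$, it gives
$\bar x_j\not\le x_l\Delta^{-1}$, and hence $\sup(\bar x_l^{-1}\bar x_j)\ge0$.
Adding the two inequalities completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

For $x,y\in A$, consider the path $R\circ\sigma_{x,y}$ from $x$ to $y$ in $A$.
These paths are $A$-equivariant. The inclusion $A\to G$ is Lipschitz, so by
Theorem~\ref{thm:G} and Lemma~\ref{lem:R} they have bounded steps and satisfy
condition (3) in the definition of semihyperbolicity.

It remains to bound distances along them from below.
Let $z$ and $z'$ be points of $\sigma_{x,y}$.
By Proposition~\ref{prop:noshort} and Lemmas~\ref{lem:R} and~\ref{lem:close}(2),
$$T(R(z),R(z'))\ge T(z,z')-2K.$$
The left side is at most a constant multiple of $d_A(R(z),R(z'))$.
By \eqref{eq:clock}, applied to the ends of $\gamma(z,z')$, we have
$T(z,z')\ge C^{-1}d(z,z')-1$.
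Since $\sigma_{x,y}$ is a uniform quasi-geodesic in $G$, it follows that
$R\circ\sigma_{x,y}$ is a uniform quasi-geodesic in $A$.

Thus $A$ is semihyperbolic, and it satisfies a quadratic isoperimetric inequality
by~\cite{AB95}. \qed

\subsection{Dehn function, centralizers and translation numbers}

\begin{corollary}
Let $A$ be an irreducible Artin group of affine type other than $\aff A_1$.
\begin{enumerate}
\item The Dehn function of $A$ is quadratic.
\item The centralizer of every element of $A$ is finitely presented, undistorted
and semihyperbolic.
\item Every finitely generated abelian subgroup of $A$ is undistorted.
In particular, every nontrivial element has positive translation number.
\item Every polycyclic subgroup of $A$ is virtually abelian.
\end{enumerate}
\end{corollary}

\begin{proof}
The group $A$ contains $\Z^2$, so it is not hyperbolic, and its Dehn function is at
least quadratic. It is torsion-free by~\cite{MS17}. The remaining statements hold
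in every torsion-free semihyperbolic group; see~\cite{AB95}
and~\cite[III.$\Gamma$.4]{BH99}.
\end{proof}

The proof also shows how to read word length from the normal form.

\begin{corollary}
The subgroup $A$ is undistorted in $G$. Up to multiplicative and additive
constants, the word length of $g\in A$ equals
$$\ell(1,g)+\sum_Yd_Y(1,g),$$
where $Y$ runs over the sheets met by the normal path from $1$ to $g$.
\end{corollary}

\begin{proof}
The first statement follows from Lemma~\ref{lem:R}.
One inequality in the second is \eqref{eq:upper}.
The other follows from Lemma~\ref{lem:position}(2), because $\gamma(1,g)$ has at
most $Cd(1,g)+C$ steps.
\end{proof}

Our paths are defined by means of winding numbers and a quasimorphism, and we do
not claim that they form a regular language.

\medskip\noindent
\textbf{Question.}\ \
Are the Artin groups of types $\aff D_n$, $\aff E_6$, $\aff E_7$, $\aff E_8$ and
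$\aff F_4$ biautomatic?

\begin{thebibliography}{DDGKM15}

\bibitem[AB95]{AB95} J. M. Alonso and M. R. Bridson, \emph{Semihyperbolic groups},
Proc. London Math. Soc. \textbf{70} (1995), 56--114.

\bibitem[Bes03]{Bes03} D. Bessis, \emph{The dual braid monoid},
Ann. Sci. \'Ecole Norm. Sup. \textbf{36} (2003), 647--683.

\bibitem[Bes99]{Bes99} M. Bestvina, \emph{Non-positively curved aspects of Artin
groups of finite type}, Geom. Topol. \textbf{3} (1999), 269--302.

\bibitem[BBF15]{BBF15} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing
group actions on quasi-trees and applications to mapping class groups},
Publ. Math. IH\'ES \textbf{122} (2015), 1--64.

\bibitem[BKL98]{BKL98} J. Birman, K. H. Ko and S. J. Lee, \emph{A new approach to the
word and conjugacy problems in the braid groups}, Adv. Math. \textbf{139} (1998),
322--353.

\bibitem[BM15]{BM15} N. Brady and J. McCammond, \emph{Factoring Euclidean isometries},
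Internat. J. Algebra Comput. \textbf{25} (2015), 325--347.

\bibitem[BH99]{BH99} M. R. Bridson and A. Haefliger, \emph{Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem[CMS10]{CMS10} F. Callegaro, D. Moroni and M. Salvetti, \emph{The $K(\pi,1)$
problem for the affine Artin group of type $\widetilde B_n$ and its cohomology},
J. Eur. Math. Soc. \textbf{12} (2010), 1--22.

\bibitem[Cha92]{Cha92} R. Charney, \emph{Artin groups of finite type are biautomatic},
Math. Ann. \textbf{292} (1992), 671--683.

\bibitem[CC05]{CC05} R. Charney and J. Crisp, \emph{Automorphism groups of some affine
and finite type Artin groups}, Math. Res. Lett. \textbf{12} (2005), 321--333.

\bibitem[CP03]{CP03} R. Charney and D. Peifer, \emph{The $K(\pi,1)$-conjecture for the
affine braid groups}, Comment. Math. Helv. \textbf{78} (2003), 584--600.

\bibitem[CLL15]{CLL15} R. Corran, E.-K. Lee and S.-J. Lee, \emph{Braid groups of
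imprimitive complex reflection groups}, J. Algebra \textbf{427} (2015), 387--425.

\bibitem[DDGKM15]{DDGKM15} P. Dehornoy, F. Digne, E. Godelle, D. Krammer and J. Michel,
\emph{Foundations of Garside theory}, European Mathematical Society, 2015.

\bibitem[Dig06]{Dig06} F. Digne, \emph{Pr\'esentations duales des groupes de tresses de
type affine $\widetilde A$}, Comment. Math. Helv. \textbf{81} (2006), 23--47.

\bibitem[Dig12]{Dig12} F. Digne, \emph{A Garside presentation for Artin--Tits groups of
type $\widetilde C_n$}, Ann. Inst. Fourier \textbf{62} (2012), 641--666.

\bibitem[HH23]{HH23} T. Haettel and J. Huang, \emph{New Garside structures and
applications to Artin groups}, arXiv:2305.11622.

\bibitem[HMS24]{HMS24} M. Hagen, A. Martin and A. Sisto, \emph{Extra-large type Artin
groups are hierarchically hyperbolic}, Math. Ann. \textbf{388} (2024), 867--938.

\bibitem[HO19]{HO19} J. Huang and D. Osajda, \emph{Metric systolicity and
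two-dimensional Artin groups}, Math. Ann. \textbf{374} (2019), 1311--1352.

\bibitem[HO21]{HO21} J. Huang and D. Osajda, \emph{Helly meets Garside and Artin},
Invent. Math. \textbf{225} (2021), 395--426.

\bibitem[Juh26]{Juh26} A. Juh\'asz, \emph{On the isoperimetric functions of a class of
Artin groups}, Groups Geom. Dyn. \textbf{20} (2026), 771--796.

\bibitem[KP02]{KP02} R. P. Kent IV and D. Peifer, \emph{A geometric and algebraic
description of annular braid groups}, Internat. J. Algebra Comput. \textbf{12} (2002),
85--97.

\bibitem[MM00]{MM00} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II:
hierarchical structure}, Geom. Funct. Anal. \textbf{10} (2000), 902--974.

\bibitem[MS17]{MS17} J. McCammond and R. Sulway, \emph{Artin groups of Euclidean type},
Invent. Math. \textbf{210} (2017), 231--282.

\bibitem[Mos97]{Mos97} L. Mosher, \emph{Central quotients of biautomatic groups},
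Comment. Math. Helv. \textbf{72} (1997), 16--29.

\bibitem[OAI26]{OAI26} OpenAI, \emph{An Artin group with no geometric CAT(0) action},
preprint, 2026, github.com/openai/math.

\bibitem[PS21]{PS21} G. Paolini and M. Salvetti, \emph{Proof of the $K(\pi,1)$ conjecture
for affine Artin groups}, Invent. Math. \textbf{224} (2021), 487--572.

\bibitem[SW00]{SW00} H. Short and B. Wiest, \emph{Orderings of mapping class groups after
Thurston}, Enseign. Math. \textbf{46} (2000), 279--312.

\end{thebibliography}

\end{document}
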